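\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\F{{\mathcal F}}

\begin{document}

\title[Local smoothing in even dimensions]{Local smoothing for Fourier integral operators in even dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the sharp local smoothing estimate for Fourier integral operators satisfying the cinematic curvature condition, in every even dimension $n\ge4$. This settles the remaining cases of the conjecture of Beltran, Hickman and Sogge for this class of operators.
\end{abstract}
\maketitle

\section{Statements of results}

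Let $n\ge 2$ and consider the Fourier integral operator
$$\F f(z)=\int_{\R^n}e^{i\phi(z,\xi)}a(z,\xi)\widehat f(\xi)\,d\xi,\qquad z=(x,t)\in\R^n\times\R.$$
Here $a$ is a symbol of order zero which has compact support in $z$ and vanishes near $\xi=0$. The phase $\phi$ is real, smooth and homogeneous of degree one in $\xi$. We assume the {\em cinematic curvature condition} of \cite{So}, \cite{MSS} on a closed conic set containing the support of $a$:
\begin{itemize}
\item[(H1)] the vectors $\partial_{\xi_j}\nabla_z\phi(z,\xi)$, $1\le j\le n$, are linearly independent;
\item[(H2)] if $N(z,\xi)\ne 0$ is orthogonal to all of them, then the Hessian of the function $\eta\mapsto \nabla_z\phi(z,\eta)\cdot N(z,\xi)$ has rank $n-1$ at $\eta=\xi$.
\end{itemize}
Thus each cone $\xi\mapsto\nabla_z\phi(z,\xi)$ has $n-1$ nonzero principal curvatures, whose signs are arbitrary. The model phase is
$$x\cdot\xi+t(\pm\xi_1^2\pm\ldots\pm\xi_{n-1}^2)/(2\xi_n).$$

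The notation $A\lesssim B$ means $A\le CB$. Constants may depend on $n$, $p$, the operator and a small parameter $\epsilon$. Unless indicated, they do not depend on any scale. We write $L^p_\alpha$ for the Sobolev space of order $\alpha$.

We prove the following {\em Local Smoothing Theorem}.

\begin{theorem}\label{t1}
Let $n\ge4$ be even and let $\frac{2(n+2)}n\le p<\infty$. Then
\begin{equation}\label{e1}
\|\F f\|_{L^p(\R^{n+1})}\lesssim\|f\|_{L^p_\alpha(\R^n)}
\end{equation}
for each $\alpha>(n-1)(\frac12-\frac1p)-\frac1p$.
\end{theorem}

This gains almost $1/p$ derivatives over the fixed time estimate of \cite{SSS}. Beltran, Hickman and Sogge \cite{BHS}, \cite{BHS2} conjectured that this gain holds under (H1) and (H2) for $p\ge\frac{2(n+1)}{n-1}$ when $n$ is odd, and for $p\ge\frac{2(n+2)}{n}$ when $n$ is even. They showed that neither range can be enlarged. They also proved the estimate for $p\ge\frac{2(n+1)}{n-1}$ in all dimensions, by extending the $l^p$ decoupling theorem of Bourgain and Demeter \cite{BD} to variable coefficients. That settled the odd dimensions. The case $n=2$ is due to Gao, Liu, Miao and Xi \cite{GLMX}, who built on the work of Guth, Wang and Zhang \cite{GWZ}. For even $n\ge4$, the range in \cite{BHS} is the best earlier one known to us. Theorem \ref{t1} completes the proof of the conjecture.

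When all the curvatures have the same sign, a larger range is expected; see Gan, He, Li and Wu \cite{GHLW} for results under this additional hypothesis. We do not settle that problem. For the full class, however, we also obtain the best exponent below the critical index.

\begin{corollary}\label{c1}
Let $n\ge4$ be even and let $2\le p\le\frac{2(n+2)}n$. Then \eqref{e1} holds for each $\alpha>(\frac n2-1)(\frac12-\frac1p)$. There is an operator satisfying {\rm (H1)} and {\rm (H2)} for which \eqref{e1} fails whenever $\alpha<(\frac n2-1)(\frac12-\frac1p)$.
\end{corollary}

A direct application of decoupling loses derivatives when $p<\frac{2(n+1)}{n-1}$. What we take from \cite{BD} is the idea behind its proof. In a Bourgain--Guth argument \cite{BG} for an indefinite quadric, the narrow part lives near a linear section. Such a section may have flat directions, but linear algebra limits their number, and each of them can be paid for by trivial $l^p$ decoupling. We apply this idea to sums of tubes. For $n=2m$, it controls the tubes whose directions are close to an $m+2$ dimensional subspace, at exactly the cost that Theorem \ref{t1} allows. The other tubes span at least $m+3$ dimensions, and this leaves enough room to treat them by classical methods.

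The resulting Kakeya inequality is the main new ingredient, and is proved in Section \ref{s2}. In Sections \ref{s3} and \ref{s4} we insert it into an induction on scales modeled on \cite{GWZ}. The wave envelopes and the use of a thin radial slice of the cone both come from that paper. A related notion of density appears in \cite{GHLW}. Variable coefficients are handled by freezing them, as in \cite{BHS} and \cite{GLMX}.

\section{A Kakeya inequality for light rays}\label{s2}

For the rest of the paper
$$n=2m\ge4,\qquad q=1+\frac1m,\qquad \sigma=1-\frac1m.$$
Note that $\sigma=(m-1)(q-1)=(n-1)(q-1)-1$. All scales, except for the frequency $\lambda$ in Section \ref{s4}, are powers of 2.

Fix a diagonal matrix $A$ of size $n-1$ with entries $\pm1$, and for $\omega\in\R^{n-1}$ let
$$Q(\omega)=\tfrac12A\omega\cdot\omega,\qquad \gamma(\omega)=(A\omega,-Q(\omega))\in\R^n.$$
The letter $\tau$ denotes a dyadic cube $\omega_\tau+[0,s)^{n-1}$ with side $s=s(\tau)\le1$ and $|\omega_\tau|\lesssim1$. For $y=(y',y_n)$ define
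$$L_\tau y=\Big(\frac{y'}s,\frac{y'\cdot\omega_\tau+y_n}{s^2}\Big),\qquad Y_{\tau,r}=\{y:|L_\tau y|\le r\}.$$
The ellipsoid $Y_{\tau,r}$ has dimensions $\sim rs\times\ldots\times rs\times rs^2$. It is a time slice of a wave envelope in the sense of \cite{GWZ}. A direct computation shows that
\begin{equation}\label{e2}
\gamma(\tau)+B(0,s^2)\subset\gamma(\omega_\tau)+CY_{\tau,1}.
\end{equation}

For a symmetric convex body $D\subset\R^n$, let $M_Dg(x)$ be the average of $g$ over $x+D$. If $D\subset D'$ and $g\ge0$ then
\begin{equation}\label{e3}
\|M_{D'}g\|_q^q\lesssim\|M_Dg\|_q^q\lesssim\Big(\frac{|D'|}{|D|}\Big)^{q-1}\|M_{D'}g\|_q^q.
\end{equation}
The first inequality follows from $M_{D'}g\lesssim M_{2D'}M_Dg$. For the second, tile $\R^n$ with parallelepipeds comparable to $D'$, and on each tile combine the trivial $L^1$ and $L^\infty$ bounds for $M_Dg$. On functions of $(x,t)$, averages and convolutions will act in $x$.

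Let $K$ be large, let $S=\R^n\times[0,K]$ and let $\Omega=K^{-1}\Z^{n-1}\cap[-2,2]^{n-1}$. Given integrable functions $G_\omega\ge0$ on $\R^n$, $\omega\in\Omega$, we put
$$G(x,t)=\sum_{\omega\in\Omega}G_\omega(x+t\gamma(\omega)),\qquad G_\tau(x,t)=\sum_{\omega\in\Omega\cap\tau}G_\omega(x+t\gamma(\omega)),$$
$$I(\kappa)=\kappa^\sigma\sum_{\tau:\,s(\tau)\ge1/\kappa}\int_S(M_{Y_{\tau,\kappa}}G_\tau)^q.$$

\begin{proposition}\label{p1}
For each $\epsilon>0$ there is $\delta>0$ such that, if $K$ is large enough and each $G_\omega$ is supported in $B(0,CK)$, then
$$\int_S(M_{B(0,1)}G)^q\lesssim\sum_{K^\delta\le\kappa\le K}\kappa^\epsilon I(\kappa).$$
\end{proposition}

Let us first explain the exponents informally. Suppose that $N$ tubes of width 1 lie in a ball of radius $K$, and that each of them meets $\nu$ unit cubes of multiplicity $\mu$. The terms $s=1/K$ and $s=1$ in $I(K)$ will suffice if
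$$\mu\nu^m\lesssim\max(K^{n-1},N/K).$$
If the directions at each cube span $m+3$ dimensions, multilinear Kakeya gives $\mu\nu^{m+2}\lesssim N$, which is enough for $\nu\ge K^{1/2}$. A bush argument gives $\mu^2\lesssim N$, which is enough for $\nu\le K^{1-1/m}$. These ranges meet because $m\ge2$. The intermediate values of $s$ are needed when the directions span at most $m+2$ dimensions, and we begin with this case.

\bigskip

The next lemma is our version of the observation on linear sections in \cite{BD}.

\begin{lemma}\label{l1}
An $m$ dimensional affine subspace $\Pi$ of $\R^n$ meets $O(s^{-(m-1)})$ of the sets $\gamma(\omega_\tau)+CY_{\tau,1}$ with $s(\tau)=s$.
\end{lemma}

\begin{proof}
We may assume that $s$ is small, and we work inside a fixed ball. Let $R(v)=v_n+Q(v')$. Each point $v$ of the set associated with $\tau$ satisfies $|R(v)|\lesssim s^2$ and $|v'-A\omega_\tau|\lesssim s$. So it suffices to cover $\{v\in\Pi:|R(v)|\lesssim s^2\}$ by $O(s^{-(m-1)})$ balls of radius $s$.

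The polynomial $R$ does not vanish identically on $\Pi$. Otherwise $Q$ would vanish on an $m$ dimensional linear subspace $W$ of $\R^{2m-1}$, and $W\subset(AW)^\perp$ would force $m\le m-1$. By compactness, the restriction of $R$ to $\Pi$ has norm $\gtrsim1$.

Fix an orthonormal basis $e_i$ for the directions of $\Pi$, and let $v\in\Pi$ satisfy $|R(v)|\lesssim s^2$. For one of the vectors $e=e_i$ or $e=e_i+e_j$ we have $|\partial_eR(v)|+|\partial_e^2R|\gtrsim1$. If $|\partial_eR(v)|\ge C's$ with $C'$ large, then $R$ has a zero within $O(s)$ of $v$ on the line $v+\R e$. If not, then $|\partial_e^2R|\gtrsim1$ and $\partial_eR$ has such a zero.

Our set therefore lies within $O(s)$ of the zero sets of $O(1)$ nonzero polynomials of degree at most two on $\Pi$. Inside a fixed ball, the $O(s)$ neighborhood of such a zero set has $m$ dimensional volume $O(s)$, uniformly in the coefficients \cite{Won}. The covering follows.
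\end{proof}

\begin{lemma}\label{l2}
Let $2\le\kappa\le K$ and let $J$ be an interval of length $\kappa$. Assume that $G_\omega=0$ unless $\omega\in\Omega'$, where $\gamma(\Omega')$ lies within $\kappa^{-2}$ of an $m+1$ dimensional affine subspace of $\R^n$. Then
$$\int_{\R^n\times J}(M_{B(0,1)}G)^q\lesssim(\log\kappa)^q\kappa^\sigma\sum_{\tau:\,s(\tau)\ge1/\kappa}\int_{\R^n\times J}(M_{Y_{\tau,\kappa}}G_\tau)^q.$$
\end{lemma}

\begin{proof}
After translating each $G_\omega$ we may take $J=[0,\kappa]$. Write the affine subspace as $v_0+V$ with $V$ linear, and let $\tilde\gamma(\omega)$ be its closest point to $\gamma(\omega)$. We only consider cubes $\tau$ which meet $\Omega'$ and have $s(\tau)\ge1/\kappa$. For each of them fix a point $v_\tau\in\tilde\gamma(\Omega'\cap\tau)$, and let
$$Z_\tau=V\cap Y_{\tau,\kappa},\qquad\|\xi\|_\tau=\sup_{y\in Z_\tau}\xi\cdot y.$$
By \eqref{e2} we have
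\begin{equation}\label{e4}
v_\tau\in\gamma(\omega_\tau)+CY_{\tau,1},\qquad|\xi\cdot(\tilde\gamma(\omega)-v_\tau)|\lesssim\kappa^{-1}\|\xi\|_\tau\quad\text{for }\omega\in\Omega'\cap\tau.
\end{equation}

Define $\tilde G_\tau$ in the same way as $G_\tau$, with $\tilde\gamma$ in place of $\gamma$. Choose a Schwartz function $\psi\ge1_{B(0,2)}$ with Fourier support in a ball so small that $\|\xi\|_\tau\le1$ there whenever $s(\tau)=1/\kappa$. Put $H_\tau=\tilde G_\tau*\psi$. On $\R^n\times J$ we have $M_{B(0,1)}G\lesssim\sum_{s(\tau)=1/\kappa}H_\tau$.

Let $\beta$ be a smooth even function which equals 1 on $[-1,1]$ and vanishes outside $[-2,2]$. Writing $\tau^+$ for the parent of $\tau$, define
$$\Delta_\tau(\xi)=\beta(\|\xi\|_\tau)-\beta(\|\xi\|_{\tau^+})\ \text{ if }s(\tau)<1,\qquad\Delta_\tau(\xi)=\beta(\|\xi\|_\tau)\ \text{ if }s(\tau)=1.$$
In the first case $\|\xi\|_\tau\sim1$ on the support of $\Delta_\tau$. Telescoping gives
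\begin{equation}\label{e5}
\sum_{s(\tau)=1/\kappa}H_\tau=\sum_{1/\kappa\le s\le1}\ \sum_{s(\tau)=s}\Delta_\tau(D)H_\tau.
\end{equation}

Fix $s$. Let $\zeta\ge1_{[0,1]}$ be a Schwartz function with compact Fourier support, and let
$$h_\tau=\zeta(t/\kappa)\,\beta(\|D\|_\tau/C_1)H_\tau.$$
Let $S_\tau$ be the multiplier operator on $\R^{n+1}$ with symbol $\Delta_\tau(\xi)\beta(\kappa(\varrho-\xi\cdot v_\tau)/C_2)$, where $\varrho$ is dual to $t$. If $C_1$ and then $C_2$ are large, \eqref{e4} shows that $\zeta(t/\kappa)\Delta_\tau(D)H_\tau=S_\tau h_\tau$.

We claim that each $(\xi,\varrho)$ belongs to the support of $O(s^{-(m-1)})$ of these symbols. This is clear for $s=1$. If $s<1$ and $(\xi,\varrho)$ is in the support associated with $\tau$, there is $y\in Z_\tau$ with $\xi\cdot y\gtrsim1$. For some $|c|\lesssim1$, the point $v_\tau+cy/\kappa$ then lies in the $m$ dimensional affine subspace
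$$\Pi=\{v\in v_0+V:\xi\cdot v=\varrho\}.$$
This point also lies in $\gamma(\omega_\tau)+CY_{\tau,1}$, so Lemma \ref{l1} proves the claim.

The operators $S_\tau$ are uniformly bounded on $L^1$. Interpolating the map $(h_\tau)\mapsto\sum S_\tau h_\tau$ between $l^1L^1$ and $l^2L^2$, we obtain the decoupling inequality
\begin{equation}\label{e6}
\Big\|\sum_{s(\tau)=s}S_\tau h_\tau\Big\|_q^q\lesssim s^{-(m-1)(q-1)}\sum_{s(\tau)=s}\|h_\tau\|_q^q=s^{-\sigma}\sum_{s(\tau)=s}\|h_\tau\|_q^q.
\end{equation}

It remains to estimate $h_\tau$. Write $B=B(0,1)$. The function $\beta(\|D\|_\tau/C_1)\psi$ is dominated by a rapidly convergent sum of normalized indicator functions of the dilates $2^j(Z_\tau+B)$. The set $Z_\tau$ contains an $m$ dimensional disk of radius $\sim\kappa s$ inside the hyperplane $y'\cdot\omega_\tau+y_n=0$. It also contains a ball of $V$ of radius $\sim\kappa s^2$. Hence
$$|Z_\tau+B|\gtrsim(\kappa s)^m(1+\kappa s^2),\qquad|Y_{\tau,\kappa}+B|\lesssim(\kappa s)^{n-1}(1+\kappa s^2).$$
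The ratio of these volumes is $O((\kappa s)^{m-1})$, and \eqref{e3} gives
$$\|h_\tau(\cdot,t)\|_q^q\lesssim\zeta(t/\kappa)^q(\kappa s)^\sigma\|M_{Y_{\tau,\kappa}}\tilde G_\tau(\cdot,t)\|_q^q.$$
For $t\in\R$, $t'\in J$ and $\omega\in\Omega'\cap\tau$, the vector $t\tilde\gamma(\omega)-t'\gamma(\omega)-(t-t')\gamma(\omega_\tau)$ lies in $C(1+|t|/\kappa)Y_{\tau,\kappa}$. Therefore
$$\|M_{Y_{\tau,\kappa}}\tilde G_\tau(\cdot,t)\|_q\lesssim(1+|t|/\kappa)^n\|M_{Y_{\tau,\kappa}}G_\tau(\cdot,t')\|_q.$$
We conclude that
$$\|h_\tau\|_q^q\lesssim(\kappa s)^\sigma\int_{\R^n\times J}(M_{Y_{\tau,\kappa}}G_\tau)^q.$$
Together with \eqref{e5} and \eqref{e6}, this proves the lemma.
\end{proof}

\bigskip

We turn to the broad case. A {\em tube} is a pair $T=(\omega,j)\in\Omega\times\Z^n$, which we identify with the set $\{(x,t)\in S:|x+t\gamma(\omega)-j|\le2n\}$. We write $\gamma_T=\gamma(\omega)$. Given a finite set $\T$ of tubes and a dyadic cube $P\subset S$, let $\T(P)$ consist of the tubes in $\T$ which meet $CP$, for a fixed large $C$.

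Let $0<\delta<1/10$ and let $K_0$ be the smallest power of 2 with $K_0\ge K^\delta$. Call a set of tubes {\em narrow} if the points $\gamma_T$ lie within $K_0^{-2}$ of an affine subspace of dimension $m+1$. Constants in exponents will depend only on $n$.

We will use the multilinear Kakeya inequality in the following form, due to Guth \cite{Gu} and Bourgain and Guth \cite{BG}; see \cite[Theorem 1]{CV}. If $2\le k\le n+1$ and $\T$ is a finite family of tubes of radius 1 in $\R^{n+1}$, with unit directions $e(T)$, then
\begin{equation}\label{e7}
\int\Big(\sum_{T_1,\ldots,T_k\in\T}|e(T_1)\wedge\ldots\wedge e(T_k)|\,1_{T_1}\cdots1_{T_k}\Big)^{\frac1{k-1}}\lesssim(\#\T)^{\frac k{k-1}}.
\end{equation}
The proof below combines \eqref{e7} with the bush argument of Bourgain \cite{Bo} and the two ends reduction of Wolff \cite{Wol}.

\begin{lemma}\label{l3}
Let $K$ be large in terms of $\delta$, and let $X$ be a set of dyadic cubes of side $K_0$ in $S$. Assume that for each $B\in X$ we are given a set $\T_B\subset\T$ of tubes meeting $B$, with $\mu\le\#\T_B\le2\mu$, such that each narrow subset of $\T_B$ has fewer than $K^{-\delta^2}\#\T_B$ elements. Then
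$$\mu^q\#X\lesssim K^{C\delta}\Big(K^{\sqrt\delta+\frac{n-1}m}\#\T+\sum_{K^{\sqrt\delta}\le\kappa\le K}\kappa^{-\frac1m}\sum_{P\text{ of side }\kappa}(\#\T(P))^q\Big).$$
\end{lemma}

\begin{proof}
For a tube $T$ and a dyadic interval $J\subset[0,K]$ with $|J|\ge K_0$, let $X_T(J)$ consist of those $B\in X$ with $T\in\T_B$ and $B\subset\R^n\times J$. Choose $J_T$ which maximizes $|J|^{-\delta^3}\#X_T(J)$, and write $X_T=X_T(J_T)$. Then
\begin{equation}\label{e8}
\#X_T(J)\le(|J|/|J_T|)^{\delta^3}\#X_T
\end{equation}
for each $J$. In particular $\sum_T\#X_T\ge K^{-\delta^3}\mu\#X$. By pigeonholing, there are $\kappa$, $\nu$ and $\T^*\subset\T$ such that $|J_T|=\kappa$ and $\nu\le\#X_T\le2\nu$ for each $T\in\T^*$, and
\begin{equation}\label{e9}
\nu\#\T^*\ge K^{-2\delta^3}\mu\#X.
\end{equation}
Trivially $\nu\lesssim\kappa$ and $\mu\lesssim K_0^nK^{n-1}$. These bounds prove the lemma if $\kappa<K^{\sqrt\delta}$, so we assume that $\kappa\ge K^{\sqrt\delta}$.

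Assign each $T\in\T^*$ to a dyadic cube $P$ of side $\kappa$ containing a member of $X_T$. Let $\T_P^*\subset\T(P)$ be the tubes assigned to $P$, and let $X_P$ be the union of their sets $X_T$. The cubes in $X_P$ lie in $CP$, so $\sum_P\#X_P\lesssim\#X$. By \eqref{e9}, at least half of the tubes in $\T^*$ are assigned to cubes $P$ for which
\begin{equation}\label{e10}
\nu\#\T_P^*\ge K^{-3\delta^3}\mu\#X_P>0.
\end{equation}
Fix such a cube, and let $N_P=\#\T_P^*$. We will prove two bounds for $\mu$.

If $T\in\T_P^*$, then \eqref{e8} shows that at least half of the pairs in $X_T\times X_T$ are separated in time by $\gtrsim_\delta\kappa$. Two cubes of side $K_0$ with this separation are met by $\lesssim_\delta K^{C\delta}(K/\kappa)^{n-1}$ common tubes. Thus
$$\nu^2N_P\lesssim K^{C\delta}(K/\kappa)^{n-1}(\#X_P)^2,$$
and \eqref{e10} leads to
\begin{equation}\label{e11}
\mu^2\lesssim K^{C\delta}(K/\kappa)^{n-1}N_P.
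\end{equation}

For $B\in X_P$, let $\mu_B\le2\mu$ be the number of $T\in\T_P^*$ with $B\in X_T$. We have $\sum_B\mu_B\ge\nu N_P$. By \eqref{e10}, the cubes with $\mu_B\ge K^{-4\delta^3}\mu$ contribute at least half of this sum, so there are $\gtrsim\nu N_P/\mu$ of them. For such a cube, a narrow set contains at most half of the $\mu_B$ tubes. Choosing one tube at a time, we find $\gtrsim\mu_B^{m+3}$ tuples $(T_1,\ldots,T_{m+3})$ in which each $\gamma_{T_i}$, $i\ge2$, is at distance at least $K_0^{-2}$ from the affine span of its predecessors. The directions in such a tuple have wedge product $\gtrsim K_0^{-2(m+2)}$.

We thicken the tubes of $\T_P^*$ to radius $CK_0$, rescale, and apply \eqref{e7} with $k=m+3$. This gives
$$\frac{\nu N_P}\mu\,\mu^{\frac{m+3}{m+2}}\lesssim K^{C\delta}N_P^{\frac{m+3}{m+2}},$$
and hence
\begin{equation}\label{e12}
\mu\nu^{m+2}\lesssim K^{C\delta}N_P.
\end{equation}

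Let $\Theta_P=\max(K^{n-1},N_P/\kappa)$. From \eqref{e11} and \eqref{e12} we get
$$\mu\kappa^{m-1}\lesssim K^{C\delta}\Theta_P,\qquad\mu\nu^{m+2}\kappa^{-1}\lesssim K^{C\delta}\Theta_P.$$
If $\nu\le\kappa^{1/2}$ then $\nu^m\le\kappa^{m-1}$, since $m\ge2$. Otherwise $\nu^m\le\nu^{m+2}\kappa^{-1}$. In both cases $\mu\nu^m\lesssim K^{C\delta}\Theta_P$. Returning to \eqref{e9} and summing over the cubes satisfying \eqref{e10}, we find
$$\mu^q\#X\lesssim K^{2\delta^3}\sum_P\mu^{1/m}\nu N_P\lesssim K^{C\delta}\sum_PN_P\Theta_P^{1/m}.$$
Since $\sum_PN_P\le\#\T$ and $N_P\le\#\T(P)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p1}]
For $T=(\omega,j)$, let $a_T$ be the integral of $G_\omega$ over $j+[0,1)^n$. Then
$$M_{B(0,1)}G\lesssim\sum_Ta_T1_T\lesssim M_{B(0,C)}G\quad\text{on }S.$$
When $s(\tau)=1/K$ we have $Y_{\tau,K}\subset B(0,C)$. H\"older's inequality on balls of radius $\sim1$ therefore gives
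\begin{equation}\label{e13}
I(K)\gtrsim K^{\sigma+1}\sum_Ta_T^q=K^{\frac{n-1}m}\sum_Ta_T^q.
\end{equation}
Only $K^{O(1)}$ of the weights $a_T$ are nonzero. By \eqref{e13} we may discard those smaller than $K^{-C}\max_Ta_T$. The others fall into $O(\log K)$ dyadic classes, and $I(\kappa)$ is monotone in the $G_\omega$. At the cost of a power of $\log K$, we may thus assume that $1\le a_T\le2$ on a set $\T$ and $a_T=0$ elsewhere. Using the terms with $s(\tau)=1$ and H\"older's inequality on spatial balls of radius $\sim\kappa$, we then also have
\begin{equation}\label{e14}
I(\kappa)\gtrsim\kappa^{\sigma+1-n(q-1)}\sum_{P\text{ of side }\kappa}(\#\T(P))^q=\kappa^{-\frac1m}\sum_{P\text{ of side }\kappa}(\#\T(P))^q.
\end{equation}

For each dyadic cube $B\subset S$ of side $K_0$, start with all the tubes in $\T$ that meet $B$. Repeatedly remove a narrow set which contains at least a fraction $K^{-\delta^2}$ of the remaining tubes. Stop when no such set exists, or when at most $K_0^{-n-1}\#\T(B)$ tubes remain. There are $O(K^{\delta^2}\log K)$ removals. Call the set of remaining tubes $\T_B$.

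We apply Lemma \ref{l2} to the part of $G$ corresponding to each removed set, with $\kappa=K_0$ and with $J$ the time interval of $B$. A tube meets $O(1)$ cubes $B$ with the same time interval. So these estimates can be added, and the total contribution of the removed sets to $\int_S(\sum_T1_T)^q$ is
$$\lesssim K^{2\delta^2}(\log K)^CI(K_0).$$

The remaining tubes contribute at most $\sum_BK_0^{n+1}(\#\T_B)^q$. The cubes for which $\#\T_B\le K_0^{-n-1}\#\T(B)$ give $O(I(K_0))$, by \eqref{e14}. We group the other cubes according to the dyadic size of $\#\T_B$ and apply Lemma \ref{l3}. By \eqref{e13} and \eqref{e14}, they give
$$\lesssim K^{C\delta}\Big(K^{\sqrt\delta}I(K)+\sum_{K^{\sqrt\delta}\le\kappa\le K}I(\kappa)\Big).$$
In every term the coefficient of $I(\kappa)$, logarithms included, is $O_\delta(\kappa^{C\sqrt\delta})$. It remains to choose $\delta$ with $C\sqrt\delta\le\epsilon$.
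\end{proof}

\section{An inequality between scales for the model cone}\label{s3}

From now on $p=2q=\frac{2(n+2)}n$, unless stated otherwise. We write $\xi=(\xi',\xi_n)$ and $\omega=\xi'/\xi_n$. Our functions will be Schwartz functions with Fourier support in $\{|\omega|\lesssim1,\ |\xi_n-1|\le1/2\}$. Multipliers are understood to include a smooth cutoff to a slightly larger region.

Let $U(t)$ be the operator with multiplier $e^{it\xi_nQ(\omega)}$. Fix a smooth function $\chi$ supported in $[-1,1]^{n-1}$ whose integer translates add up to 1, and let
$$\chi_\tau(\xi)=\chi\Big(\frac{\omega-\omega_\tau}{s(\tau)}\Big),\qquad u_\tau=\chi_\tau(D)u.$$
The Lorentz rescaling associated with $\tau$ is $\Lambda_\tau\eta=(s\eta'+\eta_n\omega_\tau,\eta_n)$. Its transpose is $s^2L_\tau$. We measure local energy using the weights
$$w_{\tau,r}(y)=|Y_{\tau,r}|^{-1}(1+|L_\tau y|^2/r^2)^{-5n}.$$
For $\tau_0=[0,1)^{n-1}$ the map $L_{\tau_0}$ is the identity, and we write $w_r=w_{\tau_0,r}$. For $r\ge1$ and $rs^2\ge1$ respectively, define
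$$[u]_r=|u|^2*w_r,\qquad[u]_{\tau,r}=|u_\tau|^2*w_{\tau,r}.$$
The Fourier support of $u_\tau$ lies in a bounded dilate of the polar body of $Y_{\tau,s^{-2}}$. Hence
\begin{equation}\label{e15}
|u_\tau|^2\lesssim[u]_{\tau,s^{-2}}.
\end{equation}

\begin{definition}
A finite family of multipliers $b_\theta$ is $(\tau,r)$-admissible if
$$\sum_\theta|\partial^\alpha(b_\theta\circ\Lambda_\tau)|^2\lesssim(rs^2)^{2|\alpha|}\quad\text{for }|\alpha|\le5n.$$
\end{definition}

\begin{lemma}\label{l4}
If the family $b_\theta$ is $(\tau,r)$-admissible, then pointwise
$$\sum_\theta|b_\theta(D)u|^2*w_{\tau,r}\lesssim|u|^2*w_{\tau,r},\qquad\Big|\sum_\theta b_\theta(D)v_\theta\Big|^2*w_{\tau,r}\lesssim\sum_\theta|v_\theta|^2*w_{\tau,r}.$$
\end{lemma}

\begin{proof}
An affine change of variables reduces matters to $\tau=\tau_0$, $r=1$ and the value at the origin. On the Fourier side, these are then estimates in the Sobolev space $H^{-5n}$. They are dual to the corresponding two estimates in $H^{5n}$, which follow from the Leibniz rule and the Cauchy--Schwarz inequality.
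\end{proof}

The following proposition passes from the scale $r$ to larger scales.

\begin{proposition}\label{p2}
For each $0<\epsilon<1$ and $\kappa_0\ge2$ there is $K$ with the following property. If $r\ge1$ and $\widehat u$ is supported in $\{\omega\in[-1,1]^{n-1},\ |\xi_n-1|\le1/K\}$, then
\begin{equation}\label{e16}
\int_{[0,Kr]^{n+1}}[U(t)u]_r(x)^q\,dxdt\lesssim\sum_{\kappa_0\le\kappa\le K}\kappa^{\sigma+\epsilon}\sum_\tau\int_{B(0,CKr)}[U(t)u]_{\tau,\kappa r}(x)^q\,dxdt.
\end{equation}
The inner sum is over the cubes with $s(\tau)\ge1/\kappa$ and $\kappa rs(\tau)^2\ge1$. The implicit constant and $C$ do not depend on $\kappa_0$, $K$ or $r$.
\end{proposition}

For large $r$ this will follow from Proposition \ref{p1}. For small $r$ we use the argument of \cite{BG}, together with the multilinear restriction theorem of Bennett, Carbery and Tao \cite[Sections 2 and 5]{BCT}; see also \cite{Be}. The theorem reads as follows. Let $2\le k\le n$, and let $S_1,\ldots,S_k$ be compact smooth hypersurfaces in $\R^n$ such that any $k$ unit normals, one to each $S_i$, are linearly independent. If $\widehat{g_i}$ is supported within $O(1/L)$ of $S_i$, then on each ball $B_L$ of radius $L$
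\begin{equation}\label{e17}
\int_{B_L}\prod_{i=1}^k|g_i|^{\frac2{k-1}}\lesssim_{\epsilon,S_1,\ldots,S_k}L^\epsilon\prod_{i=1}^k\big(L^{-1}\|g_i\|_2^2\big)^{\frac1{k-1}}.
\end{equation}

\begin{lemma}\label{l5}
Let $H\ge2$, and let $L$ be large in terms of $H$ and $\epsilon$. If $\widehat u$ is supported in $\{\omega\in[-1,1]^{n-1},\ |\xi_n-1|\le1/L\}$, then
$$\int_{[-2L,2L]^{n+1}}|U(t)u|^p\lesssim H^{2\sigma}\sum_{s(\tau)=1/H}\int_{B(0,CL)}|U(t)u_\tau|^p+L^{n+1+\sigma+\epsilon}[u]_L(0)^q.$$
The implicit constant does not depend on $H$ or $L$.
\end{lemma}

\begin{proof}
All cubes $\tau$ in this proof have side $1/H$. Write $F_\tau(x,t)=U(t)u_\tau(x)$ and $W(z)=(1+|z|)^{-100n}$. The multiplier $(1+|t|/L)^{-5n}\chi_\tau e^{it\xi_nQ(\omega)}$ is $(\tau_0,L)$-admissible, so Lemma \ref{l4} gives
\begin{equation}\label{e18}
\int|F_\tau(z)|^2W(z/L)^{1/2}dz\lesssim L^{n+1}[u]_L(0).
\end{equation}
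Since $F_\tau$ has bounded Fourier support, we also have the standard inequality
\begin{equation}\label{e19}
|F_\tau(z)|^l\lesssim\int|F_\tau(z+h)|^lW(h)\,dh,\qquad l\in\{2/m,2,p\}.
\end{equation}

Tile $[-2L,2L]^{n+1}$ by cubes $B$ of side $H$ and center $z_B$, and let $W_B(z)=W((z-z_B)/H)$. For a fixed $B$ put $c_\tau=\sup_B|F_\tau|$ and $c=\max_\tau c_\tau$. Call $\tau$ significant if $c_\tau\ge H^{-2n}c$. The sum of the other $F_\tau$ contributes $O(c^p)$ to the integral over $B$, and $c^p\lesssim\sum_\tau\int|F_\tau|^pW_B$ by \eqref{e19}.

Suppose first that the significant $\omega_\tau$ lie within $C/H$ of an affine subspace of dimension $m-1$. There are then $O(H^{m-1})$ of them. The $\xi'$ supports of the $\widehat{F_\tau}$, enlarged by $O(1/H)$, have bounded overlap. Multiply by a cutoff adapted to $B$ with Fourier support in $B(0,1/H)$. Trivial $l^p$ decoupling, that is, interpolation between $L^2$ and $L^\infty$, now gives
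$$\int_B|U(t)u|^p\lesssim H^{(m-1)(p-2)}\sum_\tau\int|F_\tau|^pW_B.$$
Note that $(m-1)(p-2)=2\sigma$. We sum over these cubes $B$. We have $\sum_BW_B\lesssim1$ everywhere, and $\sum_BW_B(z)\lesssim(H/L)^{98n}W(z/L)$ outside $B(0,CL)$. By \eqref{e18} and \eqref{e19}, the integrals over the latter region contribute $O([u]_L(0)^q)$ when $L$ is large.

For each of the other cubes $B$, choose significant $\tau_1,\ldots,\tau_{m+1}$ whose points $\omega_{\tau_i}$ span a simplex of maximal volume. All heights of this simplex exceed $C/H$. If $C$ is large, the caps
$$S_i=\{(\xi',Q(\xi')):\xi'-\omega_{\tau_i}\in[-1/H,1/H]^{n-1}\}$$
therefore satisfy the hypothesis of \eqref{e17} with $k=m+1$. Since $p=2(m+1)/m$, inequality \eqref{e19} shows that for $z=(x,t)\in B$
\begin{equation}\label{e20}
|U(t)u(x)|^p\lesssim_H\prod_{i=1}^{m+1}c_{\tau_i}^{2/m}\lesssim_H\prod_{i=1}^{m+1}\int|F_{\tau_i}(z+h_i)|^{2/m}W(h_i)\,dh_i.
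\end{equation}
Fix the $\tau_i$ and the $h_i$. Let $g_i(z)=F_{\tau_i}(z+h_i)\zeta(z/L)$, where $\zeta\ge1_{[-2,2]^{n+1}}$ is a Schwartz function with compact Fourier support. Because $|\xi_n-1|\le1/L$, the restriction of $g_i$ to each hyperplane $x_n=$ constant has Fourier support within $O(1/L)$ of $S_i$. By Bernstein's inequality in $x_n$ and \eqref{e18}, the square of the $L^2$ norm of this restriction is
$$\lesssim L^{-1}\|g_i\|_2^2\lesssim W(h_i)^{-1/2}L^n[u]_L(0).$$
Apply \eqref{e17} on each hyperplane, integrate in $x_n$ and in the $h_i$, and sum over the choices of the $\tau_i$. The cubes satisfying \eqref{e20} contribute
$$\lesssim_HL^{1+\epsilon/2}\big(L^{n-1}[u]_L(0)\big)^q=L^{n+1+\sigma+\epsilon/2}[u]_L(0)^q.$$
For large $L$, the constant depending on $H$ is at most $L^{\epsilon/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p2}]
Choose $K_1$ so large that Proposition \ref{p1} applies with $K_1$ in place of $K$, and $K_1^\delta\ge\kappa_0$. Next choose $H$ with $H^\epsilon\ge K_1$. Finally choose $K$ large in terms of $H$. The hypothesis on $u$ is invariant under translations in $(x,t)$. It therefore suffices to prove \eqref{e16} with $Kr$ replaced by a smaller length in both domains of integration, and then to sum over a tiling.

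\medskip
{\em Case 1: $r\ge K_1$.} We use the length $K_1r$, so that $|t|\le K_1r$. Let $\theta$ range over the cubes of side $1/K_1$, and let $v_\theta(x,t)=u_\theta(x+t\gamma(\omega_\theta))$. The identity
$$\xi_nQ(\omega)=\gamma(\omega_\theta)\cdot\xi+\xi_nQ(\omega-\omega_\theta)$$
shows that $v_\theta$ and $U(t)u_\theta$ are obtained from each other by the multipliers $e^{\pm it\xi_nQ(\omega-\omega_\theta)}$.

Cut these multipliers off smoothly to $|\omega-\omega_\theta|\lesssim1/K_1$. For $1\le\kappa\le K_1$ and $s=s(\tau)\ge1/\kappa$, those with $|\omega_\theta-\omega_\tau|\lesssim s$ form a $(\tau,\kappa r)$-admissible family. Indeed, after composition with $\Lambda_\tau$, the first derivatives of the phases are $O(rs)$ and the higher ones are $O(K_1rs^2)=O((rs)^2)$. Each derivative of a cutoff costs $O(K_1s)=O(rs)$. Finally, $1\le rs\le\kappa rs^2$. Lemma \ref{l4} gives
\begin{equation}\label{e21}
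[U(t)u]_r\lesssim\sum_\theta|v_\theta|^2*w_r,\qquad\sum_{\omega_\theta\in\tau}|v_\theta|^2*w_{\tau,\kappa r}\lesssim\sum_{\tau'}[U(t)u]_{\tau',\kappa r},
\end{equation}
where $\tau'$ runs over $O(1)$ cubes of side $s$ near $\tau$.

Split $|u_\theta|^2$ into its parts inside and outside $B(0,C'K_1r)$, with $C'$ large. We have $w_r(y)\lesssim w_{K_1r}(y)$ for $|y|\ge K_1r$. Thus, by \eqref{e21}, the contribution of the outer parts is bounded pointwise on $[0,K_1r]^{n+1}$ by the terms in \eqref{e16} with $\kappa=K_1$ and $s(\tau)=1$.

Use the inner parts as the functions $G_\omega$. Since $w_r\lesssim M_{B(0,r)}w_r$, we have $\|G*w_r\|_q\lesssim\|M_{B(0,r)}G\|_q$ at each time. Now apply Proposition \ref{p1}, rescaled by $r$. For $0\le t\le K_1r$, the functions $M_{Y_{\tau,\kappa r}}G_\tau$ are supported in $B(0,CK_1r)$, and they are dominated by the left side of the second inequality in \eqref{e21}. This proves \eqref{e16}.

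\medskip
{\em Case 2: $r<K_1$.} We use the length $L=K$. Split $w_r$ into its parts inside and outside $B(0,L)$. Young's inequality for the first part and Lemma \ref{l4} for the second give
$$\int_{[0,L]^{n+1}}[U(t)u]_r(x)^q\lesssim\int_{[-2L,2L]^{n+1}}|U(t)u|^p+L^{n+1}[u]_L(0)^q.$$
Apply Lemma \ref{l5} with $\epsilon/2$. By \eqref{e15}, the first resulting term is bounded by the part of \eqref{e16} with $\kappa=H^2/r$ and $s(\tau)=1/H$. Here $\kappa\ge H$ and $r\le\kappa^\epsilon$, so that $H^{2\sigma}\le\kappa^{\sigma+\epsilon}$. For the second term, Lemma \ref{l4} shows that
$$[u]_L(0)\lesssim\sum_{s(\tau)=1}[U(t)u]_{\tau,L}(x)\quad\text{when }|(x,t)|\le L.$$
So this term is bounded by the part of \eqref{e16} with $\kappa=L/r$, since $L^{\sigma+\epsilon/2}\le\kappa^{\sigma+\epsilon}$ for large $L$.
\end{proof}

\section{Local smoothing for Fourier integral operators}\label{s4}

In this section we deduce Theorem \ref{t1} and Corollary \ref{c1}. The main point is to show that, for $p=2q$, $0<\epsilon<1$ and $\widehat f$ supported in $|\xi|\sim\lambda$,
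\begin{equation}\label{e22}
\|\F f\|_p^p\lesssim\lambda^{\sigma+2\epsilon}\|f\|_p^p.
\end{equation}
Note that $\sigma/p=(n-1)(\frac12-\frac1p)-\frac1p$. We will choose $\kappa_0$ in terms of $\epsilon$, then $K$ as in Proposition \ref{p2}, and then a small $\rho$ in terms of $K$ and the phase. None of these depends on $\lambda$, which we may assume to be large.

We start with the usual normalizations. By compactness, we may localize $(z,\xi/\lambda)$ to an arbitrarily small neighborhood of one point. After a translation in $z$ and a linear change in $\xi$, this point is $(0,e_n)$. Write $\phi(z,\xi)=\xi_n\Phi(z,\omega)$ and take the $t$ axis along $N(0,e_n)$. By (H1) and (H2), linear changes in $\xi'$ and $x$ allow us to assume that
$$\nabla_x\Phi(0,\omega)=(\omega,1)+O(|\omega|^2),\qquad\partial_t\Phi(0,\omega)=Q(\omega)+O(|\omega|^3)$$
for one of the forms $Q$ from Section \ref{s2}. We localize to $|z|,|\omega|,|\xi_n/\lambda-1|\le\rho$.

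Extend $\Phi$ to all $z\in\R^{n+1}$ by multiplying the remainder in its first order Taylor expansion at $z=0$ by a cutoff adapted to $|z|\le2\rho$. Then replace $\phi(z,\xi)$ with $\lambda\phi(z/\lambda,\xi)$. For all $z$ and all $|\omega|\lesssim\rho$, the new phase satisfies
\begin{equation}\label{e23}
\begin{gathered}
\partial_z\nabla_\xi\phi=(I,0)+O(\rho),\qquad\partial_t\partial_\omega^2\Phi=A+O(\rho),\\
|\nabla_z\partial_\omega^\alpha\Phi|\lesssim_\alpha1,\qquad|\partial_\omega^\alpha\Phi|\lesssim_\alpha\lambda+|z|.
\end{gathered}
\end{equation}
We remove the amplitude by expanding it in a Fourier series in $z$. The coefficients are multipliers in $\xi$ whose $L^p$ operator norms decay rapidly.

Let $f_z=e^{i\phi(z,D)}f$. After these reductions, \eqref{e22} follows from
\begin{equation}\label{e24}
\int_{|z|\le\lambda}|f_z(0)|^pdz\lesssim\lambda^{1+\sigma+2\epsilon}\|f\|_p^p
\end{equation}
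for $\widehat f$ supported in $\{|\omega|\le\rho,\ |\xi_n-1|\le\rho\}$. For a large constant $C_0$ and $r\ge\rho^{-2}$ define
$$E(\tau,r)=\int_{|z|\le\lambda+C_0Kr}[f_z]_{\tau,r}(0)^q\,dz,\qquad E(r)=\max_{r^{-1/2}\le s\le\rho}\ \sum_{s(\tau)=s}E(\tau,r).$$

For $s(\tau)\le\rho$ and $|\omega_\tau|\lesssim\rho$, let $X_\tau(z)=\nabla_\xi\phi(z,(\omega_\tau,1))$. By \eqref{e23}, the map $z\mapsto(X_\tau(z),t)$ is a diffeomorphism of $\R^{n+1}$ with derivative $I+O(\rho)$. Taylor's formula gives
\begin{equation}\label{e25}
\phi(z,\xi)=X_\tau(z)\cdot\xi+\xi_n\Psi(z,\omega)(\omega-\omega_\tau)\cdot(\omega-\omega_\tau),
\end{equation}
where
$$\Psi(z,\omega)=\int_0^1(1-l)\,\partial_\omega^2\Phi(z,\omega_\tau+l(\omega-\omega_\tau))\,dl.$$

\begin{proposition}\label{p3}
If $\rho$ is small enough, then for $r\ge\rho^{-2}$
$$E(r)\le C_\epsilon\sum_{\kappa_0\le\kappa\le K}\kappa^{\sigma+\epsilon}(\log\kappa)E(\kappa r),$$
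where $C_\epsilon$ does not depend on $\kappa_0$, $K$, $\rho$, $r$ or $\lambda$.
\end{proposition}

\begin{proof}
Fix $\tau$ with $r^{-1/2}\le s\le\rho$ and $f_\tau\ne0$, and let $\tilde r=rs^2$. Given $z_0=(x_0,t_0)$, introduce the coordinates
$$\tilde x=s^2L_\tau(X_\tau(z)-X_\tau(z_0)),\qquad\tilde t=s^2(t-t_0).$$
Suppose that $|(\tilde x,\tilde t)|\lesssim K\tilde r$. Then $|t-t_0|\lesssim Kr$ and $|X_\tau(z)-X_\tau(z_0)|\lesssim Krs$, which implies that $|x-x_0|\lesssim\rho Kr$. By \eqref{e23},
$$\Psi(z,\omega)-\Psi(z_0,\omega)=\tfrac12(t-t_0)A+O(\rho Kr),$$
and the $\omega$ derivatives of the left side are $O(Kr)$. Since $s\le\rho$, formula \eqref{e25} gives
$$\phi(z,\Lambda_\tau\eta)-\phi(z_0,\Lambda_\tau\eta)=\tilde x\cdot\eta+\tilde t\eta_nQ(\eta'/\eta_n)+R_z(\eta),\qquad|\partial^\alpha R_z|\lesssim_\alpha\rho K\tilde r,$$
for $|\eta'|\lesssim1$ and $\eta_n\sim1$. Choose $\rho$ so small that these derivatives are at most $\tilde r/K^2$ for $|\alpha|\le5n$. Each of the multipliers $e^{\pm iR_z}$ is then $(\tau_0,\tilde r)$-admissible. It is also $(\tau',\kappa\tilde r)$-admissible for every pair $(\tau',\kappa)$ occurring in \eqref{e16} at the scale $\tilde r$. The constants depend only on $n$.

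Define $u$ by $\chi_\tau(D)f_{z_0}(y)=u(s^2L_\tau y)$. For $\rho\le1/K$ it satisfies the hypothesis of Proposition \ref{p2}, and
$$\chi_\tau(D)f_z(y)=\big(e^{iR_z(D)}U(\tilde t)u\big)(\tilde x+s^2L_\tau y).$$
The dyadic cube $\tau''=\omega_\tau+s\tau'$ satisfies $L_{\tau''}=L_{\tau'}L_\tau$ and $\chi_{\tau''}\circ\Lambda_\tau=\chi_{\tau'}$. Lemma \ref{l4} thus shows that
$$[f_z]_{\tau,r}(0)\lesssim[U(\tilde t)u]_{\tilde r}(\tilde x),$$
$$[U(\tilde t)u]_{\tau',\kappa\tilde r}(\tilde x)\lesssim[\chi_\tau(D)f_z]_{\tau'',\kappa r}(0)\lesssim[f_z]_{\tau'',\kappa r}(0).$$

Tile $\R^{n+1}$ by cubes of side $K\tilde r$ in the coordinates $(\tilde x,\tilde t)$. Apply Proposition \ref{p2} to each tile which meets the domain of $E(\tau,r)$, with $z_0$ a corner of that tile. The enlarged tiles have bounded overlap and diameter $O(Kr)$ in $z$. If $C_0$ is large, they lie in the domain of $E(\tau'',\kappa r)$. We obtain
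$$E(\tau,r)\lesssim\sum_{\kappa_0\le\kappa\le K}\kappa^{\sigma+\epsilon}\sum_{\tau''}E(\tau'',\kappa r),$$
where $\tau''$ lies within $O(s)$ of $\tau$, $s/\kappa\le s(\tau'')\le s$ and $\kappa rs(\tau'')^2\ge1$. Each $\tau''$ arises from $O(1)$ cubes $\tau$ of side $s$, and $s(\tau'')$ takes $O(\log\kappa)$ values. Summation over $\tau$ finishes the proof.
\end{proof}

\bigskip

We can now prove \eqref{e24}. Let $\lambda<r\le K\lambda$ and $r^{-1/2}\le s\le\rho$. On the domain of $E(\tau,r)$, the matrix $\Psi$ and its $\omega$ derivatives are $O(Kr)$. The second term in \eqref{e25} therefore gives rise to a $(\tau,r)$-admissible multiplier near the support of $\chi_\tau$, with a constant depending on $K$. By Lemma \ref{l4},
$$[f_z]_{\tau,r}(0)\lesssim_K\big(|f_\tau|^2*w_{\tau,r}\big)(X_\tau(z)).$$
Integrating in the coordinates $(X_\tau,t)$, we get $E(\tau,r)\lesssim_K\lambda\|f_\tau\|_p^p$. Interpolation between $L^2$ and $L^\infty$ shows that $\sum_{s(\tau)=s}\|f_\tau\|_p^p\lesssim\|f\|_p^p$. Thus, for some constant $C_K$,
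\begin{equation}\label{e26}
E(r)\le C_K(\lambda/r)^{\sigma+2\epsilon}\lambda\|f\|_p^p
\end{equation}
whenever $\lambda<r\le K\lambda$.

Choose $\kappa_0$ so large that $C_\epsilon\sum_{\kappa\ge\kappa_0}\kappa^{-\epsilon}\log\kappa\le1$, the sum being over powers of 2. Proposition \ref{p3} and downward induction on $r$ show that \eqref{e26} holds, with the same constant, for all $\rho^{-2}\le r\le K\lambda$. Only $O(1)$ cubes of side $\rho$ have $f_\tau\ne0$. So by \eqref{e15}, the left side of \eqref{e24} is $O(E(\rho^{-2}))$. This proves \eqref{e24}, and with it \eqref{e22}.

The part of $\F$ at frequency $\lambda$ has norm $O(1)$ on $L^2$ and $O(\lambda^{(n-1)/2})$ on $L^\infty$. These are the standard fixed time bounds \cite{SSS}, which apply in the coordinates above because $\partial_x\nabla_\xi\phi$ is invertible. Interpolating \eqref{e22} with the $L^\infty$ bound and summing over dyadic $\lambda$ proves Theorem \ref{t1}. At $p=2q$ we also have $\sigma/p=(m-1)(\frac12-\frac1p)$, so interpolation with the $L^2$ bound proves the first assertion of Corollary \ref{c1}.

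\bigskip

It remains to give the example. It is a variant of the concentration examples in \cite{BHS}. Write $\xi=(\eta,\zeta,\upsilon,\xi_n)\in\R^{m-1}\times\R^{m-1}\times\R\times\R$, and let
$$\phi(x,t,\xi)=x\cdot\xi+t\,\frac{\eta\cdot\zeta+\upsilon^2}{\xi_n}+\frac{|\eta|^2}{\xi_n}.$$
This phase satisfies (H1) and (H2) near the positive $\xi_n$ axis. Take an amplitude equal to 1 for $|z|\le1$ and all large $\xi$ in a narrower cone. Let
$$\widehat f(\xi)=e^{-i|\eta|^2/\xi_n}\beta_1(\eta/\lambda,\xi_n/\lambda)\beta_2(\zeta,\upsilon),$$
where $\beta_1,\beta_2\ge0$ are bump functions supported near $(0,1)$ and $0$, respectively.

We have $\|f\|_2\sim\lambda^{m/2}$, and stationary phase in $\eta$ gives $\|f\|_\infty\lesssim\lambda^{(m+1)/2}$. Hence $\|f\|_{L^p_\alpha}\lesssim\lambda^{\alpha+\frac{m+1}2-\frac1p}$ for each $p\ge2$. On the other hand, suppose that the $m$ coordinates of $x$ dual to $(\eta,\xi_n)$ have size at most $c/\lambda$, and that the other coordinates of $z$ have size at most $c$. For small $c$ there is no cancellation in the integral defining $\F f(z)$, and $|\F f(z)|\gtrsim\lambda^m$. Thus $\|\F f\|_p\gtrsim\lambda^{m-\frac mp}$. Letting $\lambda\to\infty$, we see that \eqref{e1} forces $\alpha\ge(m-1)(\frac12-\frac1p)$. This completes the proof of Corollary \ref{c1}.

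\end{document}
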